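\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=.9in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\SFH}{SFH}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Prime alternating links are determined by their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ and $L'$ be hyperbolic alternating links in $S^3$. We prove that every homeomorphism between their exteriors extends to $S^3$. It follows that two prime non-split alternating links with isomorphic groups are isotopic up to mirror image, and that every isometry of a hyperbolic alternating link complement comes from a symmetry of the link.
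\end{abstract}
\maketitle

\section{Introduction}
The \emph{exterior} of a link $L\subset S^3$ is the complement of an open tubular neighborhood of $L$. A homeomorphism between two link exteriors extends to $S^3$ exactly when it takes meridians to meridians. By a theorem of Gordon and Luecke \cite{GL} this always happens for non-trivial knots. For links it can fail in two ways.
\begin{enumerate}
\item Different links can have the same exterior. Whitehead \cite{Wh} found infinitely many by twisting along an unknotted component, and there are other constructions; see \cite{Go}.
\item An exterior can have symmetries which are not symmetries of the link, even when the link is hyperbolic \cite{HW,MiT2}.
\end{enumerate}
In this paper we show that neither happens among hyperbolic alternating links. Our main result, Theorem \ref{thm:main}, says that every homeomorphism between the exteriors of two such links preserves the meridians. There is no restriction on the number of components or on the diagrams. We obtain the following two theorems.

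\begin{theorem}\label{thm:group}
Let $L$ and $L'$ be prime non-split alternating links. If $\pi_1(S^3-L)\cong\pi_1(S^3-L')$, then $L'$ is isotopic to $L$ or to its mirror image.
\end{theorem}

\begin{theorem}\label{thm:sym}
Let $L$ be a hyperbolic alternating link, and let $\operatorname{Sym}(S^3,L)$ be the group of isotopy classes of self-homeomorphisms of the pair. Then the natural maps give isomorphisms
\[
\operatorname{Sym}(S^3,L)\cong\operatorname{Isom}(S^3-L)\cong\operatorname{Out}(\pi_1(S^3-L)).
\]
\end{theorem}

The flyping theorem of Menasco and Thistlethwaite \cite{MT} describes the homeomorphisms of pairs between prime alternating links, and Boyle \cite{Bo} used it to classify their involutions. Both results need the meridians to be given. By the theorems above, flypes and reflections also classify the complements and the groups, and Boyle's list contains every orientation-preserving isometric involution of a hyperbolic alternating link complement.

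Mangum and Stanford \cite{MS} asked for classes of links whose members are distinguished by their complements, and showed that the homologically trivial Brunnian links form such a class. Millichap and Trapp \cite{MiT1} proved the same for flat fully augmented links, although in that class some homeomorphisms do move the meridians. Greene \cite{Gr} and Howie \cite{Ho} characterized alternating links by their spanning surfaces, and Howie characterized alternating knot exteriors. For links, however, the notion of a spanning surface again depends on the meridians.

Our proof recognizes a meridian as the slope along which Dehn filling simplifies the exterior the most. For most components we measure this with the Thurston norm, and apply Gabai's theorem that only one filling can reduce the norm of a given class \cite{G2}. This leaves the components which cross only one other component and link it non-trivially. For these we use finer information about the norm, together with the rank of sutured Floer homology.

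\subsection{Organization}
Section \ref{sec:basic} fixes notation and defines the exceptional components. Section \ref{sec:norm} computes the Thurston norm from a diagram and draws three consequences. Section \ref{sec:twist} counts Kauffman states in order to rule out twisting along an exceptional component. Section \ref{sec:main} states and proves the main theorem and deduces Theorems \ref{thm:group} and \ref{thm:sym}.

\section{Meridians and Pendant Components}\label{sec:basic}
In this section we set up the comparison between two alternating links with the same exterior. Until Section \ref{sec:main}, $L=K_0\cup\dots\cup K_{n-1}$ is a hyperbolic alternating link with $n\geq2$, and $D$ is a reduced alternating diagram for $L$, regarded as a 4-valent graph in $S^2$. By Menasco \cite{Me}, $D$ is connected, it is \emph{prime} (no two edges disconnect it), and it is not the standard diagram of a torus link $T(2,k)$. We write $D-K_i$ for the diagram obtained by erasing $K_i$.

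Let $X$ be the exterior of $L$, with boundary tori $T_i$, meridians $\mu_i$ and longitudes $\lambda_i$. We use the same symbols for slopes and for their homology classes, and we write $X(s)$ for the filling of one torus along a slope $s$. The $\mu_i$ are a basis of $H_1(X)$, in which $\lambda_i=\sum_{j\ne i}\operatorname{lk}(K_i,K_j)\mu_j$. Let $\{e_i\}$ be the dual basis of $H^1(X)=H_2(X,\partial X)$, and let $V_i$ be the image of $H_1(T_i;\Q)$ in $H_1(X;\Q)$.

Suppose that $X$ is also identified with the exterior of a second alternating link $L'$. We use primes for the objects belonging to $L'$, numbered so that $\mu_i'$ lies on $T_i$. The spaces $V_i$ are the same for both links.

\begin{definition}
The torus $T_i$ is \emph{changed} if $\mu_i$ and $\mu_i'$ are different slopes.
\end{definition}

\begin{definition}
A component $K_i$ is \emph{pendant} in $D$ if it crosses exactly one other component $K_j$, and $\operatorname{lk}(K_i,K_j)\neq0$. We call $K_j$ its \emph{host}. A pendant component may also cross itself.
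\end{definition}

\begin{lemma}\label{lem:four}
A pendant component crosses its host at least four times.
\end{lemma}
\begin{proof}
Otherwise there are two such crossings. They cut the component into two arcs, which lie in different faces of the rest of the diagram. Since $D$ is prime, neither arc crosses itself. The component is then an embedded circle, and by primeness there are no crossings on either side of it. So $L$ is the Hopf link, which is not hyperbolic.
\end{proof}

\begin{definition}
A class $\phi\in H^1(X;\Z)$ is \emph{generic for} $T_i$ if it vanishes on $V_i$, and is non-zero on each $\mu_j$ and each $\mu_j'$ which does not lie in $V_i$.
\end{definition}

Generic classes exist, since we only need to avoid finitely many proper subspaces of the annihilator of $V_i$. (If that annihilator is zero then $\phi=0$ is generic.) For $j\neq i$, the class $\mu_j$ lies in $V_i$ exactly when $\lambda_i$ is a non-zero multiple of $\mu_j$. This gives the following lemma.

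\begin{lemma}\label{lem:generic}
Let $\phi$ be generic for $T_i$. If $K_i$ is not pendant, then $\phi(\mu_j)\ne0$ for some component $K_j$ which crosses $K_i$. If $\lambda_i$ is a non-zero multiple of $\mu_k$, then $\phi(\mu_j)=0$ exactly for $j=i,k$. \qed
\end{lemma}

\section{The Thurston Norm}\label{sec:norm}
In this section we study the Thurston norm $x$ on $H^1(X)$. It is a genuine norm because $X$ is hyperbolic. We write $\Delta_L$ for the multivariable Alexander polynomial, and for an integral class $\phi$ we set
\[
\Delta_\phi(\tau)=\Delta_L\bigl(-\tau^{\phi(\mu_0)},\dots,-\tau^{\phi(\mu_{n-1})}\bigr).
\]
We will use the following results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item \cite[Corollary 6.18]{G1} The Thurston norm of a compact oriented $3$-manifold does not change if singular surfaces are allowed in its definition.
\item \cite{Mc} The width of the Newton polytope of $\Delta_L$ in the direction $\phi$ is at most $x(\phi)$. In particular the breadth of $\Delta_\phi$ is at most $x(\phi)$.
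\item \cite[Corollary 2.4]{G2} If $\phi$ vanishes on $T_i$, there is at most one slope $s$ on $T_i$ for which the norm of $\phi$ in $X(s)$ is less than $x(\phi)$.
\end{enumerate}
\end{theorem}

\begin{definition}
Given $\phi\in H^1(X;\Z)$, orient $L$ so that every $\phi(\mu_i)$ is non-negative, and give the edges of $K_i$ the \emph{weight} $\phi(\mu_i)$. At a crossing $v$, let $\phi^o(v)$ and $\phi^u(v)$ be the weights of the overstrand and the understrand. Let $w(\phi)$ be half the total weight of the edges. Since $D$ alternates, $w(\phi)=\sum_v\phi^o(v)$. A \emph{cycle} is an embedded circle in $D$ which follows the orientation of $L$. Let $\nu(\phi)$ be the largest size of a family of cycles, with repetitions allowed, which uses each edge at most as often as its weight.
\end{definition}

The weights form a circulation: at each crossing, inflow equals outflow. Hence any family as above extends to a \emph{decomposition}, which uses each edge exactly as often as its weight.

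\begin{proposition}\label{prop:norm}
We have $x(\phi)=w(\phi)-\nu(\phi)$, and this number is the breadth of $\Delta_\phi$.
\end{proposition}

When all weights are $1$ this is the genus theorem of Crowell \cite{Cr} and Murasugi \cite{Mu}. Ozsv\'ath and Szab\'o \cite{OS4} showed that $\Delta_L$ determines the Thurston norm of an alternating link, and related extensions of Seifert's algorithm appear in \cite{DM,Ci}. We need explicit surfaces, so we give a direct proof along the lines of Crowell's.

We begin with the surfaces. Take a decomposition into $\nu(\phi)$ cycles, and draw $L$ close to a horizontal plane. Round off each cycle wherever it turns at a crossing, as in Seifert's algorithm. Span it by a disk which hangs vertically from the cycle and is capped off far below the plane. At each crossing, as many cycles turn from the overstrand to the understrand as the other way. Pair these turns, and join each pair by a half-twisted band. The result is an oriented singular surface whose boundary runs $\phi(\mu_i)$ times along $K_i$. Its interior meets $L$ once for each time a cycle goes straight along an overstrand, at a point of the understrand. Removing a neighborhood of $L$ gives a singular surface $\Sigma_\phi$ in $X$ representing $\phi$. Each arrival of a cycle along an overstrand accounts for one band or one puncture, so
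\begin{equation}\label{eq:upper}
-\chi(\Sigma_\phi)=w(\phi)-\nu(\phi).
\end{equation}
Every component of $\Sigma_\phi$ represents a non-zero class, so by Theorem \ref{thm:known}(1) it has negative Euler characteristic. Therefore $x(\phi)\leq w(\phi)-\nu(\phi)$.

For the opposite inequality we use a second orientation of the diagram.

\begin{definition}
Let $E$ be a connected oriented alternating diagram. The \emph{Crowell graph} is $E$ with each edge directed from the end where it passes under to the end where it passes over. The boundary of each face is a directed closed walk in this graph. Two edges leave each crossing, a \emph{left exit} and a \emph{right exit}, named for their side of the overstrand. An \emph{arborescence} with root $r$ is a choice of exit at each crossing other than $r$, such that following the exits always leads to $r$.

The \emph{left corner} at a crossing $v$ is the corner to the left of both strands, and the \emph{right corner} is opposite to it. Let $o(v)$ be the edge of the overstrand which bounds the left corner. Given a non-negative integer circulation $f$ on $E$, we say that left exits have cost $0$ and that the right exit at $v$ has cost $f(o(v))$. The \emph{cost} of an arborescence is the total cost of its exits.
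\end{definition}

Here and below, cycles and circulations refer to the orientation of the link. The induction in the next proof is modeled on Edmonds' algorithm for optimum branchings \cite{Ed}.

\begin{lemma}\label{lem:minmax}
The least cost $P(f)$ of an arborescence with root $r$ equals the largest size of a family of cycles which avoid $r$, have $r$ on their right, and use each edge $e$ at most $f(e)$ times.
\end{lemma}
\begin{proof}
Given an arborescence and such a cycle $C$, follow the exits from a crossing of $C$ to $r$, and let $v$ be the last crossing on $C$. The exit chosen at $v$ lies to the right of $C$. So at $v$ the cycle either follows the overstrand or turns around the left corner. In both cases it uses $o(v)$, and the chosen exit is the right exit. At most $f(o(v))$ cycles of a family are assigned to $v$ in this way, so the family has at most $P(f)$ members.

For the converse we induct on $\sum_e f(e)$, and may assume $P(f)>0$. Then some crossing cannot reach $r$ by exits of cost $0$. So there is a non-empty set $Z$ of crossings, not containing $r$, which is closed under exits of cost $0$ and is strongly connected by them.

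Choose a function $\iota$ on the faces which increases by $f(e)$ on crossing an edge $e$ from right to left. Let $h(v)$ be its value at the left corner of $v$, which is its largest value at $v$. Observe that
\begin{equation}\label{eq:index}
\text{the larger value of $\iota$ beside an exit $e$ of $v$ is } h(v)-\cost(e).
\end{equation}
Thus $h$ does not decrease along exits of cost $0$, and so it has a constant value $h_0$ on $Z$. Let $\Omega$ be the non-empty set of faces with $\iota=h_0$ which have a corner in $Z$. By \eqref{eq:index} the exit bounding such a corner has cost $0$, so the next corner of the face is also in $Z$. Hence all corners of the faces in $\Omega$ are in $Z$, and any face adjacent to $\Omega$ but not in it has $\iota<h_0$. It follows that $\partial\Omega$ is a sum of cycles, made of edges with $f>0$ and crossings in $Z$. No face at $r$ is in $\Omega$, so one of these cycles $C$ has $r$ on its right.

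It remains to show that $P(f-C)\geq P(f)-1$. Take a cheapest arborescence for $f-C$, follow it from $Z$ to $r$, and let $v$ be the last crossing in $Z$. Redirect the other crossings of $Z$ towards $v$, along exits which have cost $0$ for $f$. The result is an arborescence. The two cost functions agree outside $Z$ and differ by at most $1$ at $v$, so its cost for $f$ is at most $P(f-C)+1$.
\end{proof}

From now on $f$ is the weight function of $\phi$, so that the right exit at $v$ costs $\phi^o(v)$.

\begin{lemma}\label{lem:crowell}
Up to a unit, the sum of $\tau^{\cost(T)}$ over the arborescences $T$ of $D$ with root $r$ is $(1+\tau^{\phi^u(r)})\Delta_\phi(\tau)$.
\end{lemma}
\begin{proof}
Index each Wirtinger generator by the crossing which its arc passes over. Let $t_o$ and $t_u$ be the variables of the two strands at $v$. The row of the Alexander matrix for $v$ is $(1-t_u)y_v+t_oy_a-y_b$, where $a$ and $b$ are the ends of the right and left exits. (The other convention inverts the variables, which only changes $\Delta_L$ by a unit.) Deleting the row and column of $r$ leaves a determinant $(1-t_o)\Delta_L$, where $t_o$ is taken at $r$. Now multiply each column by $1-t$, where $t$ is the variable of its arc, and divide each row by its $1-t_u$. The rows become $(1-t_o)y_v+t_oy_a-y_b$. Each component passes over as often as it passes under, so the determinant becomes $(1-t_u)\Delta_L$, where $t_u$ is taken at $r$. Substituting $t_i=-\tau^{\phi(\mu_i)}$ turns the matrix into the weighted Laplacian of the Crowell graph, and the lemma follows from the directed matrix-tree theorem.
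\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:norm}]
Fix a root $r$ and put $k=\phi^o(r)+\phi^u(r)$. Let $P^+$ be the least cost of an arborescence, and let $P^-$ be the least cost when left and right are interchanged. The greatest cost is $w(\phi)-\phi^o(r)-P^-$. So by Lemma \ref{lem:crowell} the breadth of $\Delta_\phi$ is $w(\phi)-(P^++P^-+k)$. By \eqref{eq:upper} and Theorem \ref{thm:known}(2), it is enough to show that $\nu(\phi)\geq P^++P^-+k$.

Given a decomposition and a face $F$, let $\rho(F)$ be the number of cycles with $F$ on their right minus the number with $F$ on their left. If we put $F$ at infinity, $\rho(F)$ is the total rotation number of the cycles. Left and right turns cancel at each crossing, so $\rho(F)$ does not depend on the decomposition. Let $F_L$ and $F_R$ be the faces at the left and right corners of $r$. Exactly $k$ cycles of a decomposition pass through $r$, and these have $F_L$ on their left and $F_R$ on their right. Hence $\rho(F_R)-\rho(F_L)=2k$.

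Extend the family given by Lemma \ref{lem:minmax} to a decomposition. At least $P^++k$ of its cycles have $F_R$ on their right, so $\nu(\phi)\geq2(P^++k)-\rho(F_R)$. In the same way $\nu(\phi)\geq2(P^-+k)+\rho(F_L)$. Adding these inequalities finishes the proof.
\end{proof}

We now draw three consequences. The first one deals with all components which are not pendant.

\begin{corollary}\label{cor:drop}
If $K_i$ is not pendant and $\phi$ is generic for $T_i$, then the norm of $\phi$ in $X(\mu_i)$ is less than $x(\phi)$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:generic} a strand of positive weight crosses $K_i$. After turning the diagram over if necessary, it crosses over $K_i$. Since $K_i$ has weight $0$, the cycles on this strand go straight, and so $K_i$ punctures $\Sigma_\phi$. The components of $\Sigma_\phi$ have negative Euler characteristic, and $-\chi(\Sigma_\phi)=x(\phi)$. Filling in the punctures along $K_i$ gives a singular surface of smaller norm in $X(\mu_i)$, and Theorem \ref{thm:known}(1) applies.
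\end{proof}

The second consequence is an inequality of a kind familiar from sutured manifold theory; compare \cite{Sc,Ta,BT}. In our situation it has a short proof.

\begin{lemma}\label{lem:one}
Suppose that $K_0$ is pendant with host $K_1$, and that $\operatorname{lk}(K_0,K_1)=\pm1$. Let $Q\subset X$ be an orientable essential surface, and let $N$ be the geometric intersection number of $\partial Q$ with $\mu_0$. Then $N\leq-\chi(Q)$.
\end{lemma}
\begin{proof}
Consider a largest decomposition for $e_1$. If two of its cycles cross, they do so at least twice. Exchanging their arcs between two such crossings gives two closed walks, which are cycles by maximality, and it reduces the number of places where cycles cross. So we may take the cycles to be the Seifert circles of $K_1$, and then $S=\Sigma_{e_1}$ can be made embedded. It is connected and $-\chi(S)=x(e_1)$. The numbers of times that $K_1$ passes over and under $K_0$ are both odd. By Lemma \ref{lem:four}, after turning the diagram over we may assume that the first is at least $3$. Then $\partial S\cap T_0$ consists of at least three meridians with algebraic sum $\pm1$, so both orientations occur.

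Cut $X$ along $S$, producing two copies $S_+$ and $S_-$ of $S$. The tori which meet $S$ are cut into annuli. Call an annulus \emph{one-sided} if both of its ends lie on $S_+$ or both lie on $S_-$, and \emph{two-sided} otherwise. At least two of the annuli in $T_0$ are one-sided. Let $R_\pm$ be the union of $S_\pm$ with its one-sided annuli. Each of $S$, $R_+$ and $R_-$ can be regarded as a connected surface in $X$ with essential boundary which realizes $x(e_1)$. So all three are incompressible, and $S$ is essential.

Isotope $Q$ so that $\partial Q$ meets $\partial S$ minimally and every arc and circle of $Q\cap S$ is essential in both surfaces. For a component $F$ of $Q$ cut along $S$, let $a_F$ and $b_F$ count the arcs of $\partial F$ in one-sided and two-sided annuli. Then $b_F$ is even, $\sum a_F\geq2N$, and
\[
-\chi(Q)=\sum_F\frac{a_F}{2}+\sum_F\Bigl(\frac{b_F}{2}-\chi(F)\Bigr).
\]
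It is therefore enough to rule out a disk $F$ with $b_F=0$. The boundary of such a disk lies in $R_+$, say, and so it bounds a disk $F'\subset R_+$. The cores of the annuli are essential in $X$, so they meet $F'$ only in arcs. If there are no such arcs, then $\partial F$ is a circle of $Q\cap S$ which is inessential in $S$. Otherwise an outermost arc in $F'$ exhibits an arc of $Q\cap S$ which is inessential in $S$. Both are contradictions.
\end{proof}

The third consequence restricts how two meridians can mix in homology.

\begin{lemma}\label{lem:short}
Suppose that $K_0$ and $K_1$ cross each other at least four times. If $a$ and $b$ are integers with $|a|>|b|>0$, then $x(ae_0+be_1)>x(e_0)$.
\end{lemma}
\begin{proof}
Orient $L$ so that $a>b>0$. Given a linear order on the crossings, let $2\xi_i$ be the number of ascending edges of $K_i$ minus the number of descending edges. Every cycle has a descending edge, so Proposition \ref{prop:norm} gives
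\[
x(ae_0+be_1)\geq a\xi_0+b\xi_1=(a-b)\xi_0+b(\xi_0+\xi_1).
\]
We will find an order with $\xi_0=x(e_0)$ and $\xi_0+\xi_1>0$.

By the Lucchesi--Younger theorem \cite{LY}, the largest number of edge-disjoint cycles in a planar directed graph equals the least number of edges meeting all cycles. So we can order the crossings on $K_0$ in such a way that $\xi_0=x(e_0)$. Call the crossings between $K_0$ and $K_1$ \emph{mixed}, and let $2m\geq4$ be their number. If $K_0$ has $c$ self-crossings, then its graph has first Betti number $c+1$, so $\nu(e_0)\leq c+1$. Therefore $x(e_0)\geq m-1$, and equality requires that $\nu(e_0)=c+1$ and that $K_0$ crosses no third component. In particular it suffices to arrange that $\xi_1>1-m$.

First suppose that $K_1$ has crossings which are not mixed. Insert all of these into the order as one consecutive block. By reversing the block if necessary, we may assume that the edges within it contribute at least $0$ to $\xi_1$. The mixed crossings cut $K_1$ into $2m$ arcs, of which some number $d\leq2m-1$ are single edges. For any other arc, the first and last edges together contribute $1$ to $\xi_1$ if the arc starts below the block and ends above it, $-1$ in the opposite case, and $0$ otherwise. If $d=0$, or if one of the single edges ascends, put the block at the top. Then $\xi_1\geq\min(0,1-d/2)>1-m$. Otherwise all single edges descend, and we put the block between the ends of one of them. Since $K_1$ is closed, the other arcs contribute at least $1$ in total, and again $\xi_1\geq1-d/2>1-m$.

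Now suppose that every crossing on $K_1$ is mixed. Then $\xi_1\geq1-m$, with equality only if our order on the mixed crossings is, cyclically, the reverse of their order along $K_1$. We are done unless this happens and also $x(e_0)=m-1$. In that case $L=K_0\cup K_1$ and $\nu(e_0)=c+1$. If $c=0$, the two components visit the crossings in opposite cyclic orders, so $D$ is the standard diagram of $T(2,2m)$, which is excluded. So $K_0$ has a self-crossing $v$. The graph of $K_0$ has a homology basis of edge-disjoint cycles, so $v$ cuts it into two closed curves which meet only at $v$. Since $D$ is reduced, $K_1$ crosses each of these curves, and hence crosses each at least twice. Moving the lowest crossing to the top does not change $\xi_0$, so we may assume that $v$ is lowest. We can then shuffle the crossings of the two curves together in any way without changing $\xi_0$. This produces at least two cyclic orders on the mixed crossings, and one of them has $\xi_1>1-m$.
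\end{proof}

\section{Kauffman States and Twisting}\label{sec:twist}
In this section we prove the following proposition.

\begin{proposition}\label{prop:twist}
Suppose that $\lambda_0=\ell\mu_1$ in $H_1(X)$ with $\ell\neq0$. If $T_1$ is not changed, then $T_0$ is not changed.
\end{proposition}

Throughout the section we assume that $\lambda_0=\ell\mu_1\neq0$, and we fix a class $\phi$ which is generic for $T_0$. By Lemma \ref{lem:generic}, the components of weight $0$ are exactly $K_0$ and $K_1$. The highest and lowest coefficients of $\Delta_\phi$ agree up to sign, and we write their absolute value as $\sigma/2$. The plan is to show that a certain Floer group has rank less than $\sigma/4$ after filling along a meridian, and that this cannot happen for both $\mu_0$ and $\mu_0'$ if they differ.

\begin{definition}
Let $E$ be a connected diagram with a marked edge, and put a star in each of the two faces beside this edge. A \emph{state} \cite{Ka} places a marker in one corner of each crossing, so that each face without a star receives exactly one marker. If $E$ is oriented and weighted, the \emph{cost} of a state is the sum of $\phi^o(v)$ over the crossings $v$ whose marker is to the left of the overstrand.
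\end{definition}

Choose a crossing $r$ at which $K_0$ passes over $K_1$, and mark one of its exits $e_*$. This also marks an edge of $K_1$ in $D-K_0$. The next lemma is a form of Kauffman's correspondence between states and trees.

\begin{lemma}\label{lem:states}
Choosing at each crossing $v\ne r$ the exit which is not beside the marker gives a cost-preserving bijection from the states of $D$ to the arborescences with root $r$.
\end{lemma}
\begin{proof}
Suppose that the chosen exits contain a closed loop. The loop avoids $r$, so it bounds a disk without stars. Let this disk have $p$ interior crossings, and let $q$ exits point into it from crossings on the loop. Then it has $2p+q$ interior edges. It contains $p+q$ markers, and so it has $p+q$ faces. This contradicts Euler's formula, so the exits form an arborescence. Conversely, the edges outside an arborescence form a spanning tree of the dual graph. The only way to place markers beside them is on the side away from $e_*$ in this tree, and doing so gives a state.
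\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $K_0$ is pendant, and let $P$ be the least cost of a state of $D$. Then every state of $D-K_0$ has cost in $[P,P+x(\phi)]$, and fewer than $\sigma/4$ of these states have cost $P$.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:states} and \ref{lem:crowell} and Proposition \ref{prop:norm}, the states of $D$ have costs in $[P,P+x(\phi)]$, and exactly $\sigma$ of them have cost $P$. The diagram $D-K_0$ is connected, and both strands have weight $0$ at every crossing on $K_0$. We use two ways of extending a state of a connected diagram $E$ without moving its markers.
\begin{enumerate}
\item[(a)] Suppose that $E$ was obtained by smoothing a crossing. Restoring the crossing cuts a face in two. Put the new marker in the half which has no marker or star.
\item[(b)] Suppose that we add a closed curve $C$ which crosses $E$. If $C$ is embedded, it cuts each face into pieces arranged in a tree, and one piece contains the old marker or star. Assign to each edge of $C$ the adjacent piece farther from that one. Put a marker in each assigned piece, either always at the start of its edge or always at the end. This gives two extensions. If $C$ is not embedded, smooth its self-crossings to obtain a single embedded circle, and then use (a). Again we get two extensions.
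\end{enumerate}
By (b), each state of $D-K_0$ extends to a state of $D$ of the same cost, which proves the first claim. Let $N$ be the number of states of $D-K_0$ of cost $P$. We must show that $\sigma>4N$, and we may assume that $N>0$.

Suppose that $K_0$ has a self-crossing. Since $D$ is reduced, both smoothings there are connected. One turns $K_0$ into two closed curves, which we can add to $D-K_0$ one after the other, and the other leaves a single curve. By (b) and (a) these give four and two extensions respectively, which are distinguished by the marker at the self-crossing. So $\sigma\geq6N$.

Now suppose that $K_0$ is embedded. List its crossings in order as $v_0=r,u_0,\dots,v_{m-1},u_{m-1}$, where $m\geq2$ by Lemma \ref{lem:four}. The exits of $u_i$ run along $K_0$, \emph{forward} to $v_{i+1}$ and \emph{backward} to $v_i$. The two extensions in (b) give arborescences $T_f$ and $T_b$ which agree away from $K_0$, with all the $u_i$ pointing forward in $T_f$ and all pointing backward in $T_b$.

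In any arborescence, the path from a crossing $v_i\neq r$ first returns to $K_0$ at some $u_j$. We say that $v_i$ \emph{leads to} $u_j$, and that $u_j$ is \emph{used}. At least one $u_j$ is used and at least one is not. Switching the exit at the first unused $u_j$ creates no loop and preserves the set of used crossings, so it is an involution on arborescences. Applying it to each $T_f$ and $T_b$, we obtain a list of $4N$ distinct arborescences of cost $P$. In each of them all used crossings point the same way. It remains to find one more arborescence of cost $P$.

Let $m\geq3$, and take one pair $T_f,T_b$. Then $u_{m-1}$ is used in $T_f$, and some $v_i$ leads to $u_0$ in $T_b$. If $u_0$ is used in $T_f$, make it point backward, to the root. If it is not, do the same and also give $v_i$ its exit from $T_b$. In both cases we get an arborescence of cost $P$ in which $u_0$ is used and points backward, while some other used crossing points forward. It is not on our list.

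Finally let $m=2$. Since $L\ne T(2,4)$, there is a crossing on one side of $K_0$, say the inside. The tangle inside $K_0$ is then connected, because $D$ is prime. Any loop-free choice of exits away from $K_0$ extends to an arborescence, so the cost can be minimized separately on the two sides. For $j=0,1$, close up the inside tangle by joining its end at $u_{1-j}$ to its end at $v_1$, and joining its end at $u_j$ to its end at $v_0$ through a kink. For a suitable kink this is a connected alternating diagram. Its arborescences rooted at the kink are the loop-free inside choices for which the inside exit of $v_1$ leads to $u_j$. The edges of positive weight are the same in both closures, so by Lemma \ref{lem:minmax} the least cost does not depend on $j$. Hence there is an arborescence of cost $P$ for which both exits of $v_1$ lead to the same $u_j$. Its choices away from $K_0$ force $u_j$ to point to $v_0$, so they cannot be shared by a pair $T_f,T_b$. It is therefore not on our list.
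\end{proof}

We now recall what we need from sutured Floer homology, with coefficients in $\F=\Z/2$. Let $s$ be a slope on $T_0$, and let $\gamma=(\gamma_i)_{i\neq0}$ be slopes on the other tori. Write $X(s,\gamma)$ for $X(s)$ with two oppositely oriented sutures of slope $\gamma_i$ on each $T_i$. The class $\phi$ extends over $X(s)$. It gives each relative $\mathrm{Spin}^c$ structure a \emph{degree} $\frac12\langle c_1,\phi\rangle$, where $c_1$ is defined using a translation-invariant trivialization on the boundary.

\begin{theorem}\label{thm:floer}
\leavevmode
\begin{enumerate}
\item \cite{J2,J3} Let $S\subset X(s)$ be an embedded surface dual to $\phi$ with no closed components. Suppose that on each torus its boundary consists of coherently oriented essential curves which meet the sutures minimally. Put $2y=-\chi(S)+\sum|\phi(\gamma_i)|$. Then $\SFH(X(s,\gamma))$ is supported in degrees in $[-y,y]$, and its part in degree $-y$ is the sutured Floer homology of the decomposition along $S$.

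\item \cite{J1,OS1,OS3,Ma} The group $\SFH(X(\mu_0,\mu))$ is the link Floer homology of $L-K_0$, and it has the same dimension in degrees $d$ and $-d$. If $D-K_0$ is connected, it is the homology of a complex with one generator for each state of $D-K_0$ and each subset $I\subset\{2,\dots,n-1\}$. Up to an overall shift and sign, this generator has degree $\cost+\sum_{i\in I}|\phi(\mu_i)|$.

\item \cite{FJR,Tu} Let $\rho\colon H_1(X(s))\to\Q(\tau)^\times$ be a homomorphism which is non-trivial on each $\gamma_i$ and on the core $\kappa$ of the filling. Up to a unit, $\rho$ sends the $\mathrm{Spin}^c$-graded Euler characteristic of $\SFH(X(s,\gamma))$ to
\[
\frac{\rho(\Delta_L)}{1-\rho(\kappa)}\prod_{i\neq0}\bigl(1-\rho(\gamma_i)\bigr).
\]

\item \cite[Theorem 9.14]{OS2}, \cite{HM,GW} Let $C(s)$ be the Floer complex of $X(s,\gamma)$ over $\F[T^{\pm1}]$, with coefficients twisted by $\kappa$. If the slopes $\alpha$ and $s$ intersect once and $k\neq0$, there is a degree-preserving exact triangle whose terms are
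\[
\SFH(X(\alpha,\gamma)),\qquad \SFH(X(\alpha+ks,\gamma)),\qquad H_*\bigl(C(s)/(T^{k}-1)\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The complex in (2) comes from the Heegaard diagram of a link projection, and the degrees are read from the Fox derivatives of the Dehn presentation. The triangle in (4) is proved for closed manifolds in \cite{OS2,HM}, and for sutured manifolds with $k=\pm1$ in \cite{GW}. The same proof gives (4) as stated. The three sets of attaching curves differ only in a punctured torus, where the model computation takes place, and in the hat theory no polygon crosses the puncture. The maps preserve degree because $\phi$ is dual to a surface disjoint from $T_0$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
Suppose that $T_0$ is changed. Since $\lambda_0=\pm\ell\mu_1'$ in homology, $\lambda_0$ is also the longitude of $K_0'$. So the hypotheses are symmetric in $L$ and $L'$, and we may assume that $\sigma'\leq\sigma$. Both $\{\mu_0,\mu_1\}$ and $\{\mu_0',\mu_1\}$ are bases of $V_0\cap H_1(X;\Z)$. Hence, with suitable orientations, $\mu_0'=\mu_0+q\lambda_0$ for some $q>0$.

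Choose a surface $S\subset X$ as in Theorem \ref{thm:floer}(1) which is disjoint from $T_0$ and has $-\chi(S)=x(\phi)$. (If $\phi=0$ it is empty.) Put $2y=x(\phi)+\sum|\phi(\mu_i)|$. With meridional sutures $\gamma=\mu$, let $R(s)$ and $R_k(s)$ be the dimensions in degree $-y$ of $\SFH(X(s,\mu))$ and of $H_*(C(s)/(T^k-1))$.

We first claim that
\begin{equation}\label{eq:small}
R(\mu_0)<\sigma/4\qquad\text{and}\qquad R(\mu_0')<\sigma/4.
\end{equation}
If $K_0$ is not pendant, then $R(\mu_0)=0$ by Corollary \ref{cor:drop} and Theorem \ref{thm:floer}(1). If $K_0$ is pendant, then by Lemma \ref{lem:count} the degrees of the generators in Theorem \ref{thm:floer}(2) lie in an interval of length $2y$. The weights $\phi(\mu_i)$ with $i\geq2$ are non-zero, so fewer than $\sigma/4$ generators lie at the end of this interval corresponding to cost $P$. If $R(\mu_0)\neq0$, then by symmetry the interval is $[-y,y]$ and the homology has dimension $R(\mu_0)$ at both ends. This proves the first inequality.

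For the second, note that on any changed torus $T_i$ with $i\neq0$, both $\mu_i$ and $\mu_i'$ cross $\partial S$, since $\phi$ is generic. Whichever of them we use as sutures, decomposing along $S$ leaves one suture parallel to $\partial S$ in each annulus of $T_i-\partial S$. So the decompositions of $X(\mu_0',\mu)$ and $X(\mu_0',\mu')$ are the same. By Theorem \ref{thm:floer}(1) we may compute $R(\mu_0')$ with the sutures $\mu'$, and the argument above gives $R(\mu_0')<\sigma'/4\leq\sigma/4$.

Next let $\epsilon\colon H_1(X)\to\{\pm1\}$ send every $\mu_i$ to $-1$. We claim that
\begin{equation}\label{eq:large}
R_k(s)\geq k\sigma/2\qquad\text{whenever }\epsilon(s)=1\text{ and }k\geq1.
\end{equation}
Apply Theorem \ref{thm:floer}(3) to $\rho(h)=\epsilon(h)\tau^{\phi(h)}$. We have $\rho(\kappa)=\rho(\mu_1)=-1$, so the Euler characteristic is sent to $\Delta_\phi(\tau)\prod_{i\geq2}(1+\tau^{\phi(\mu_i)})$. This polynomial has breadth $2y$ by Proposition \ref{prop:norm}. So its coefficient in degree $-y$ is an extreme coefficient, namely $\pm\sigma/2$. The complex $C(s)/(T^k-1)$ has $k$ times this Euler characteristic, and \eqref{eq:large} follows.

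There are now three cases. If $\ell$ is even, then $\epsilon(\lambda_0)=1$, and the exact triangle gives
\[
\sigma/2\leq R_q(\lambda_0)\leq R(\mu_0)+R(\mu_0').
\]
If $\ell$ and $q$ are both odd, then $\epsilon(\mu_0')=1$, and so $R(\mu_0')=R_1(\mu_0')\geq\sigma/2$. Both cases contradict \eqref{eq:small}.

Finally suppose that $\ell$ is odd and $q$ is even. The ring $\F[T^{\pm1}]$ is a principal ideal domain, so $C(\lambda_0)$ is a sum of free complexes of rank one or two. Since $T^2-1$ divides $T^q-1$, comparing the summands gives $R_2(\lambda_0)\leq R_q(\lambda_0)$. Put $s=\mu_0+\lambda_0$. Then $\epsilon(s)=1$, and $\mu_0-2s$ is the slope $\mu_0+2\lambda_0$. Using \eqref{eq:large} and three exact triangles, we obtain
\[
\sigma\leq R_2(s)\leq R(\mu_0)+R(\mu_0+2\lambda_0)\leq2R(\mu_0)+R_2(\lambda_0)\leq3R(\mu_0)+R(\mu_0').
\]
This also contradicts \eqref{eq:small}.
\end{proof}

\section{Homeomorphisms of Alternating Link Exteriors}\label{sec:main}
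In this section we combine the results above to prove the main theorem.

\begin{theorem}\label{thm:main}
Let $L$ and $L'$ be alternating links in $S^3$, with $L$ hyperbolic. Then every homeomorphism from the exterior of $L$ to the exterior of $L'$ takes meridians to meridians, and so extends to a homeomorphism $(S^3,L)\to(S^3,L')$.
\end{theorem}

We first show that the hypotheses are needed, and deduce the theorems from the introduction.

\begin{example}
Twisting along an unknotted component of a hyperbolic alternating link preserves the exterior and changes a meridian. By Theorem \ref{thm:main}, the resulting link is never alternating. On the other hand, one full twist along a component of $T(2,4)$ produces its mirror image, so the theorem fails for torus links. If we first tie a right-handed trefoil in the other component, the same twist relates two composite alternating links. These are neither isotopic nor mirror images, because both summands are chiral. So Theorem \ref{thm:group} fails without primeness.
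\end{example}

\begin{proof}[Proof of Theorem \ref{thm:group}]
By \cite{Me}, each of the links is hyperbolic or is a torus link $T(2,\pm k)$ with $k\geq2$. The two cases are distinguished by the center of the group. The group of $T(2,k)$ modulo its center is trivial for $k=2$, is $\Z/2*\Z/k$ for odd $k$, and is $\Z*\Z/(k/2)$ for even $k\geq4$. So the group determines $k$. In the hyperbolic case, Mostow--Prasad rigidity gives a homeomorphism of the exteriors, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
For any hyperbolic link, the second isomorphism is Mostow--Prasad rigidity, and $\operatorname{Sym}(S^3,L)$ is the subgroup of isometries which preserve the meridians; see \cite{HW}. By Theorem \ref{thm:main} this subgroup is the whole group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For knots this is \cite{GL}, so let $n\geq2$. Identify the two exteriors by the homeomorphism, and use the notation of Section \ref{sec:basic}. By Corollary \ref{cor:drop} and Theorem \ref{thm:known}(3),
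\begin{equation}\label{eq:pendant}
\text{if $T_i$ is changed, then $K_i$ is pendant in $D$ or $K_i'$ is pendant in $D'$.}
\end{equation}
Suppose that some torus is changed. After relabeling, and exchanging the links if necessary, $T_0$ is changed and $K_0$ is pendant with host $K_1$. By Proposition \ref{prop:twist}, $T_1$ is also changed. Put $\ell=\operatorname{lk}(K_0,K_1)$ and $\ell'=\operatorname{lk}(K_0',K_1')$. We claim that
\begin{equation}\label{eq:pair}
V_0=V_1\qquad\text{and}\qquad|\ell|=|\ell'|\geq2.
\end{equation}
Note that if $V_0=V_1$, then $|\ell|$ and $|\ell'|$ are both the index of $H_1(T_1)$ in $V_1\cap H_1(X;\Z)$.

First let $n=2$. Then $V_0=V_1=H_1(X;\Q)$, and we must rule out $|\ell|=1$. We use the checkerboard surfaces $B$ and $W$ of $D'$, as in \cite{Ho,Ic}. The frontiers of their regular neighborhoods are essential \cite{Au,MT}. If $D'$ has $c$ crossings, then $-\chi(B)-\chi(W)=c-2$. If $K_i'$ has $c_i$ edges, then the boundary curves of $B$ and $W$ on $T_i$ differ by $\pm c_i\mu_i'$. Since $T_i$ is changed, these two curves together meet $\mu_i$ at least $c_i$ times. If $|\ell|=1$, then Lemma \ref{lem:one} applies to both components of $L$, and gives $c_i\leq c-2$ for $i=0,1$. This is impossible, because $c_0+c_1=2c$.

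Now let $n\geq3$. Since $D$ is connected, $K_1$ is not pendant. By \eqref{eq:pendant}, $K_1'$ is pendant, with some host $K_k'$. The link $L-K_1$ is split, so $X$ contains an essential planar surface $Q$ whose boundary consists of curves of slope $\mu_1\neq\mu_1'$. We have $-\chi(Q)<|\partial Q|$. So Lemma \ref{lem:one}, applied to $K_1'$, shows that $|\operatorname{lk}(K_1',K_k')|\geq2$. Thus $\lambda_1'$ is not primitive in $H_1(X)$. The class $\mu_1$ is primitive and is an integral combination of $\mu_1'$ and $\lambda_1'$, so its $\mu_1'$-coefficient is non-zero. But $\mu_1$ also lies in $V_0$, which is spanned by $\mu_0'$ and $\lambda_0'$. Hence $\ell'\neq0$, and so $k=0$. Then $\mu_1$ and $\mu_0'$ are independent elements of $V_0\cap V_1$. This proves \eqref{eq:pair}.

By \eqref{eq:pair}, in each link the components numbered $0$ and $1$ have linking number zero with all the others. So $\{e_0,e_1\}$ and $\{e_0',e_1'\}$ are both bases for the group of classes which vanish on every $T_i$ with $i\geq2$. Since $T_0$ is changed, we have $\mu_0'=p\mu_0+q\ell\mu_1$ in homology, where $q\neq0$ and $p$ is coprime to $q\ell$. The class $e_1'$ vanishes on $\mu_0'$, so
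\[
e_1'=\pm(q\ell\,e_0-p\,e_1).
\]
Because $|q\ell|\geq2$, the two coefficients are non-zero and have different absolute values. The components $K_0$ and $K_1$ cross at least $2|\ell|\geq4$ times, so Lemma \ref{lem:short} gives $x(e_1')>\min(x(e_0),x(e_1))$. Since $T_1$ is changed, the same holds for $e_0'$. Therefore
\[
\min\bigl(x(e_0'),x(e_1')\bigr)>\min\bigl(x(e_0),x(e_1)\bigr).
\]
This last argument used only \eqref{eq:pair} and the fact that $T_0$ and $T_1$ are changed, and these are symmetric in $L$ and $L'$. So the opposite inequality also holds. This contradiction shows that no torus is changed.
\end{proof}

\end{document}
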